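\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathscr U}
\newcommand{\V}{\mathscr V}
\newcommand{\cP}{\mathscr P}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cR}{\mathscr R}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\ns}[1]{{}^*\!#1}
\newcommand{\tp}{\mathrm{tp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Nonpositive curvature is coarsely stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every separable Alexandrov space of nonpositive curvature embeds coarsely into a stable metric space, and hence into a reflexive Banach space. For separable spaces this answers a question of Eskenazis, Mendel and Naor (2018), who expected the opposite answer, and it gives a structural reason for their theorem that nonpositive curvature is not coarsely universal. We show that the metric of such a space is within a factor $\sqrt2$ of a kernel whose iterated limits commute, and that this factor is optimal. As an application, a Banach space of nontrivial type that embeds coarsely into an Alexandrov space of nonpositive curvature is superreflexive. We also prove that every separable reflexive Banach space embeds coarsely into a stable metric space, as asked by Kalton (2007).
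\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Hadamard space}, or Alexandrov space of global nonpositive curvature, we mean a complete geodesic metric space $(X,d)$ with the following property. If $w$ lies on a geodesic from $a$ to $b$ and $d(a,w)=\lambda d(a,b)$, where $\lambda\in[0,1]$, then
\begin{equation}\label{eq:cat0}
\forall\, z\in X,\qquad d(z,w)^2\le (1-\lambda)d(z,a)^2+\lambda d(z,b)^2-\lambda(1-\lambda)d(a,b)^2.
\end{equation}
The basic theory can be found in~\cite{BH99}.

A map $f$ between metric spaces is a \emph{coarse embedding} if $\omega(d(x,y))\le d(f(x),f(y))\le\Omega(d(x,y))$ for all $x,y$, where $\omega,\Omega:[0,\infty)\to[0,\infty)$ are nondecreasing and $\omega$ is unbounded. A metric space $(Y,\rho)$ is \emph{stable} if
\begin{equation}\label{eq:stable}
\lim_{m\to\infty}\lim_{n\to\infty}\rho(x_m,y_n)=\lim_{n\to\infty}\lim_{m\to\infty}\rho(x_m,y_n)
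\end{equation}
whenever $(x_m)$ and $(y_n)$ are bounded sequences and both sides exist.

The following statement will be deduced from the sharper Theorem~\ref{thm:kernel} below.

\begin{theorem}\label{thm:main}
Every separable Hadamard space embeds coarsely into a stable metric space, and therefore into a reflexive Banach space.
\end{theorem}

Gromov~\cite{Gro93} asked whether anything obstructs coarse embeddings into infinite dimensional spaces of nonpositive curvature. Eskenazis, Mendel and Naor~\cite{EMN19} found an obstruction, showing that $\ell_p$ embeds coarsely into no Hadamard space when $p>2$. They also asked whether there is a structural explanation of non-universality, namely whether every Hadamard space embeds coarsely into a stable metric space~\cite[Question~24]{EMN19}. They regarded a positive answer as a fundamental result, but suspected that the answer is negative. Theorem~\ref{thm:main} shows that it is positive for separable spaces.

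The sign of the curvature matters here. Every metric space embeds coarsely into an Alexandrov space of nonnegative curvature~\cite{ANN18}, while stable spaces are not coarsely universal. The closest earlier work is as follows.

\begin{enumerate}
\item Condition~\eqref{eq:stable} originates in Grothendieck's criterion for weak compactness~\cite{Grot52}. Krivine and Maurey~\cite{KM81} introduced it for norms, Garling~\cite{Gar82} considered it for metrics, and Raynaud~\cite{Ray83} applied it to uniform embeddings.

\item Kalton~\cite{Kal07} developed its coarse theory. We will use three of his results.
\begin{enumerate}
\item[(K1)] Every stable metric space embeds coarsely into a reflexive Banach space.
\item[(K2)] The space $c_0$, the James space, and the disjoint union of the interlacing graphs do not embed coarsely into any reflexive Banach space.
\item[(K3)] A Banach space of nontrivial type that embeds coarsely into a reflexive Banach space is reflexive.
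\end{enumerate}

\item Baudier, Schlumprecht and Zs\'ak~\cite{BSZ} studied upper stability, a relaxation of stability in which iterated limits need only be comparable. They showed that reflexive spaces have this property.

\item Expanders do not embed coarsely into Hadamard manifolds~\cite{Wan98,IN05}, but Kondo~\cite{Kon12} constructed Hadamard spaces that contain expanders. Hence the reflexive space in Theorem~\ref{thm:main} cannot be taken to be a Hilbert space.

\item General Hadamard spaces have sharp metric cotype $2$~\cite{EMN19}, and they satisfy the quadratic metric Kwapie\'n--Sch\"utt inequality~\cite{LWZ26}. These inequalities exclude particular spaces, but they do not produce an embedding of the Hadamard space itself.
\end{enumerate}

Two limitations should be stated at the outset. Our proof uses separability in an essential way. Also, locally finite spaces are automatically stable, so our results do not bear on the existence of expanders, or of non-embeddable spaces of bounded geometry, for all Hadamard targets~\cite[Questions~9 and~19]{EMN19}.

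\subsection{Stable kernels}
A \emph{kernel} on a metric space $(X,d)$ is a function $\kappa:X\times X\to[0,\infty)$ that is bounded on bounded sets. Call it \emph{stable} if for all bounded sequences $(x_m),(y_n)$ and all ultrafilters $\U,\V$ on $\N$,
\begin{equation}\label{eq:stable kernel}
\lim_{m\to\U}\lim_{n\to\V}\kappa(x_m,y_n)=\lim_{n\to\V}\lim_{m\to\U}\kappa(x_m,y_n).
\end{equation}
The transpose of a stable kernel is stable, and so is a continuous function of finitely many stable kernels. The kernel $\mathbf 1_{\{x\ne y\}}$ is stable. Indeed, either of its iterated limits vanishes exactly when one point equals $x_m$ for $\U$-most $m$ and equals $y_n$ for $\V$-most $n$.

\begin{theorem}\label{thm:kernel}
Every separable Hadamard space $(X,d)$ carries a symmetric stable kernel $\kappa$ such that
\begin{equation}\label{eq:sqrt2}
\forall\, x,y\in X,\qquad d(x,y)\le\kappa(x,y)\le\sqrt2\, d(x,y).
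\end{equation}
\end{theorem}

The factor $\sqrt2$ is optimal; see Section~\ref{sec:constant}. The kernel $\kappa$ need not satisfy the triangle inequality, but in the coarse category this is easily repaired.

\begin{lemma}\label{lem:metric}
Let $C>1$, and let $\kappa$ be a symmetric stable kernel on a metric space $(X,d)$ with $1+d\le 1+\kappa\le C(1+d)$. Then $\rho(x,y)=\mathbf 1_{\{x\ne y\}}\log\big(C(1+\kappa(x,y))\big)$ is a stable metric on $X$, and
$$
\log(1+d)\le\rho\le\log(1+d)+2\log C.
$$
\end{lemma}

\begin{proof}
The two bounds are immediate. They show that $\rho$ and $d$ have the same bounded sets, so $\rho$ satisfies~\eqref{eq:stable}. For distinct $x,y,z\in X$ we have
\begin{equation*}
e^{\rho(x,z)}\le C^2\big(1+d(x,z)\big)\le C\big(1+d(x,y)\big)\cdot C\big(1+d(y,z)\big)\le e^{\rho(x,y)+\rho(y,z)}.\qedhere
\end{equation*}
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:kernel}, Lemma~\ref{lem:metric} and (K1).

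\subsection{Reflexive Banach spaces}
Kalton asked whether (K1) has a converse~\cite[Section~6]{Kal07}; see also~\cite{BSZ}. We are not aware of an earlier solution. A much simpler version of the ideas behind Theorem~\ref{thm:kernel} gives the following answer, which is proved in Section~\ref{sec:reflexive}.

\begin{theorem}\label{thm:reflexive}
Every separable reflexive Banach space embeds coarsely into a stable metric space.
\end{theorem}

A coarse embedding of a separable space can be assumed to have countable image: precompose it with a map that moves each point by at most $1$ into a countable dense subset. Therefore, by Theorem~\ref{thm:reflexive} and (K1), the two conclusions of Theorem~\ref{thm:main} are equivalent for every separable metric space.

\subsection{Non-embeddability}
The following consequences concern arbitrary Hadamard targets, separable or not.

\begin{corollary}\label{cor:nonembed}
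If a separable metric space embeds coarsely into a Hadamard space, then it embeds coarsely into a reflexive Banach space. In particular, none of the spaces in {\rm(K2)} embeds coarsely into a Hadamard space.
\end{corollary}

\begin{proof}
We may assume that the image is countable. The smallest set that contains it and is closed under taking midpoints is countable, and its closure is a separable Hadamard space. Apply Theorem~\ref{thm:main}.
\end{proof}

This gives a new solution of Gromov's problem. It also yields the following restriction on Banach spaces.

\begin{corollary}\label{cor:super}
A Banach space of nontrivial type that embeds coarsely into a Hadamard space is superreflexive.
\end{corollary}

\begin{proof}
Let $f:E\to X$ be such an embedding, and let $\widetilde E$ be an ultrapower of $E$. Choose a bounded representing sequence for each element of $\widetilde E$ and apply $f$ to it termwise. This gives a coarse embedding of $\widetilde E$ into an ultralimit of $X$, which is again a Hadamard space. Every separable closed subspace of $\widetilde E$ has nontrivial type, so it is reflexive by Corollary~\ref{cor:nonembed} and (K3). Thus every ultrapower of $E$ is reflexive.
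\end{proof}

\section{Scope of the earlier methods and remaining questions}\label{sec:scope}

This section is informal and is not used in the proofs.

\subsection{Metric cotype}
The obstruction of~\cite{EMN19} and that of Corollary~\ref{cor:nonembed} are incomparable. The former excludes the stable spaces $\ell_p$ with $p>2$. On the other hand, there are nonreflexive Banach spaces of cotype $2$ and nontrivial type~\cite{PX87}. These have sharp metric cotype $2$ by~\cite{MN08}, and they are excluded by Corollary~\ref{cor:super}.

\subsection{Weak limits and projections}
The proof of Theorem~\ref{thm:reflexive} uses the projections of a Schauder basis. They have finite rank, they commute, and they respect weak limits. The natural substitutes in a Hadamard space are the nearest point projections onto convex hulls of finite sets. These do not commute, they need not respect asymptotic centers, and their ranges need not be compact~\cite{Goo26,Lyt26}. So the linear proof does not carry over.

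\subsection{Repeated interchanges of limits}
On a bounded space, a kernel extends continuously to the space of ultrafilters on $X\times X$. It is stable if it takes equal values at the two ultrafilters that appear in~\eqref{eq:stable kernel}. We must therefore control the distance along the smallest closed equivalence relation that identifies all such pairs of ultrafilters.

A single interchange of limits alters the distance by a factor of at most $\sqrt2$. The difficulty is that these losses could accumulate as one alternately composes interchanges and passes to limits. We prevent this by constructing a closed equivalence relation in which any two equivalent pairs are linked in one step. The two pairs look alike from a hyperfinite subset of the space, and each of them is \emph{free} over this subset. Freeness is an amalgamation property. It is modeled on nonforking in model theory, and the relations $\sim_k$ below are a variant of Shelah's strong types~\cite{She90}. No results of stability theory are used.

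\subsection{Open questions}
Separability enters through a linearly ordered exhaustion by finite sets. The sharp constant in~\eqref{eq:cat0} enters through Lemma~\ref{lem:strong}.

\begin{question}
Does Theorem~\ref{thm:main} hold for nonseparable Hadamard spaces? Does it hold for the separable barycentric spaces of~\cite{EMN19}?
\end{question}

The metric of Lemma~\ref{lem:metric} is discrete and grows logarithmically.

\begin{question}
Does every separable Hadamard space embed uniformly into a reflexive Banach space? Can the coarse embedding be taken to have polynomial compression?
\end{question}

\section{Proof of Theorem~\ref{thm:kernel}}

It suffices to treat bounded spaces. Indeed, the closed balls $B_s$ of radius $s\in\N$ about a fixed point are separable Hadamard spaces. Suppose that $\kappa_s$ is as required on $B_s$. Put $\kappa(x,y)=\kappa_s(x,y)$, where $s$ is least with $x,y\in B_s$. Along a bounded sequence and an ultrafilter, the least $s$ with $x_m\in B_s$ is constant for most $m$. Hence $\kappa$ is stable.

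After rescaling, we assume throughout this section that $X$ has diameter at most $1$.

\subsection{Approximation by finite sets}
Fix nonempty finite sets $F_1\subseteq F_2\subseteq\cdots$ whose union is dense in $X$, such that $F_{j+1}$ contains the midpoint of any two points of $F_j$. For $x\in X$ write $r_j(x)=d(x,F_j)$, and choose $p_j(x)\in F_j$ with $d(x,p_j(x))=r_j(x)$.

\begin{lemma}\label{lem:net}
For every $\e>0$ and $x\in X$, the set $\{p_j(x):j\in\N\}$ can be covered by at most $8/\e^2+2$ closed balls of radius $\e$.
\end{lemma}

\begin{proof}
For $i\le j$, the midpoint of $p_i(x)$ and $p_j(x)$ belongs to $F_{j+1}$. So~\eqref{eq:cat0} gives
$$
d\big(p_i(x),p_j(x)\big)^2\le 4\big(r_i(x)^2-r_{j+1}(x)^2\big).
$$
Partition $[0,1]$ into at most $4/\e^2+1$ intervals of length at most $\e^2/4$. The indices $j$ for which $r_j(x)^2$ lies in a given interval form a block of consecutive integers. Remove the last index of the block, if it has one. The points $p_j(x)$ with the remaining indices are within $\e$ of one another.
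\end{proof}

\begin{lemma}\label{lem:few}
Let $\eta\in(0,1]$, let $z_1,\ldots,z_L\in X$, and let $j_1\le\cdots\le j_{L+1}$ be positive integers. Suppose that for each $a\le L$, every point of every geodesic from $z_a$ to a point of $F_{j_a}$ is within $\eta^2/24$ of $F_{j_{a+1}}$. Then for each $t\in X$, at most $8/\eta^2$ indices $a$ satisfy $d(t,z_a)<r_{j_a}(z_a)-\eta$.
\end{lemma}

\begin{proof}
Let $a$ be such an index, and put $c=p_{j_a}(t)$ and $D=d(c,z_a)$. Then $D\ge r_{j_a}(z_a)>d(t,z_a)+\eta$. Let $w$ be the point at distance $\eta/2$ from $c$ on the geodesic to $z_a$. By~\eqref{eq:cat0} with $\lambda=\eta/(2D)\le 1/2$,
$$
d(t,w)^2\le(1-\lambda)r_{j_a}(t)^2+\lambda(D-\eta)^2-\lambda(1-\lambda)D^2\le r_{j_a}(t)^2-\frac{\eta^2}{4}.
$$
Since $w$ is within $\eta^2/24$ of $F_{j_{a+1}}$ and $d(t,w)\le 1$, we get $r_{j_{a+1}}(t)^2\le r_{j_a}(t)^2-\eta^2/8$. The numbers $r_j(t)^2$ lie in $[0,1]$ and do not increase with $j$, so the lemma follows.
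\end{proof}

\subsection{Indistinguishable tuples}
Put $S=X\sqcup\N$. Fix a nonstandard extension of a superstructure containing $S$ and $\R$, in which every family of at most $2^{\mathfrak c}$ internal sets with the finite intersection property has a common element; see~\cite{CK90}. We use only transfer and this saturation property. Since $|X|\le\mathfrak c$, all the families of conditions below have cardinality at most $2^{\mathfrak c}$. Saturation also applies to countably many unknowns, by regarding them as the initial entries of one internal sequence.

For $x,y\in\ns X$ and $k\in\ns\N$, the symbols $d(x,y)$ and $r_k(x)$ denote the \emph{standard parts} of the extended functions. The map $p_k:\ns X\to\ns F_k$ is given by transfer. Inequality~\eqref{eq:cat0} remains valid in $\ns X$.

A \emph{tuple} is a finite or countable family of elements of $\ns S$. A \emph{standard condition} on a tuple requires that a specified finite subtuple belong to $\ns A$, for some $A\subseteq S^n$.

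A \emph{sieve} on $S^n$ is a sequence $\cP=(\cP_j)_{j\in\N}$ of finite partitions of $S^n$. For $k\in\ns\N$ and $a,b\in(\ns S)^n$, write $a\sim_k b$ if $a$ and $b$ lie in the same cell of $\ns\cP_k$ for every sieve $\cP$. For countable tuples, require this of all corresponding finite subtuples. This is an equivalence relation, and it passes to subtuples.

A \emph{stem} is a nondecreasing sequence $\bk=(k_i)_{i\in\N}$ of elements of $\ns\N$. Write $a\sim_\bk b$ if $a\sim_{k_i}b$ for every $i\in\N$.

\begin{lemma}\label{lem:sim}
Let $k,l\in\ns\N$.
\begin{enumerate}
\item[(a)] If $k\le l$ and $a\sim_l b$, then $a\sim_k b$.
\item[(b)] If $a\sim_k b$, then $(k,a)$ and $(k,b)$ satisfy the same standard conditions. In particular, $(x,y)\sim_k(x',y')$ implies $d(x,y)=d(x',y')$.
\item[(c)] If $x,x'\in\ns X$ and $x\sim_k x'$, then $p_k(x)=p_k(x')$, and $d(x,c)=d(x',c)$ for all $c\in\ns F_k$.
\item[(d)] If $a,b$ are finite tuples with $a\sim_k b$, then for every tuple $c$ there is a tuple $c'$ with $(a,c)\sim_k(b,c')$. The same holds with a stem $\bk$ in place of $k$.
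\end{enumerate}
\end{lemma}

\begin{proof}
For (a), replace $\cP_j$ by the common refinement of $\cP_1,\ldots,\cP_j$. For (b), given $A\subseteq\N\times S^n$, let $\cP_j$ consist of the section of $A$ at $j$ and its complement. For (c), fix $s\in\N$ and let $\cP_j$ classify the points $x\in X$ by $p_j(x)$ and by the integers $\lfloor s\,d(x,c)\rfloor$ for $c\in F_j$.

For (d), saturation and common refinement reduce us to a finite tuple $c$, of length $m$ say, and a single sieve $\cP$ on $S^{n+m}$. Let $\cQ_j$ classify $\sigma\in S^n$ by the collection of cells of $\cP_j$ that meet $\{\sigma\}\times S^m$. The tuples $a$ and $b$ lie in the same cell of $\ns\cQ_k$. Hence the cell of $\ns\cP_k$ that contains $(a,c)$ also contains some $(b,c')$. The statement for stems follows from this, from (a), and from saturation.
\end{proof}

\subsection{Free pairs}

\begin{definition}\label{def:free}
A pair $(x,y)\in(\ns X)^2$ is \emph{right-free} over a stem $\bk$ if for all $i,q\in\N$ and all $t,z\in(\ns X)^q$ there are $y'\in\ns X$ and $z'\in(\ns X)^q$ such that
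\begin{equation}\label{eq:free}
(y',z')\sim_{k_i}(y,z),\qquad (x,y')\sim_{k_i}(x,y),\qquad d(t_\alpha,z'_\beta)\ge r_{k_{i+1}}(z_\beta)\ \text{ for all }\alpha,\beta.
\end{equation}
The pair is \emph{free} over $\bk$ if both $(x,y)$ and $(y,x)$ are right-free over $\bk$. Two pairs $(x,y)$ and $(u,v)$ are \emph{linked} if there is a stem $\bk$ over which both are free and for which $x\sim_\bk u$ and $y\sim_\bk v$.
\end{definition}

Thus $y$ and any companions $z$ can be replaced by an indistinguishable copy that has the same position relative to $x$ and whose companions are far from prescribed test points $t$. By repeating entries, we may allow $t$ and $z$ to have different lengths. Note that linked pairs are not required to satisfy $(x,y)\sim_\bk(u,v)$.

We need to express freeness by standard conditions. Fix $q\in\N$, $\e\in(0,1]$, a sieve $\cP$ on $S^{1+q}$ and a sieve $\cQ$ on $S^2$. Let $\Theta=\Theta(q,\e,\cP,\cQ)$ be the set of all $(x,y,j,j')\in X^2\times\N^2$ with the following property. For all $t,z\in X^q$ there are $y'\in X$ and $z'\in X^q$ such that
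\begin{equation}\label{eq:theta}
\begin{gathered}
(y',z')\text{ and }(y,z)\text{ share a cell of }\cP_j,\qquad (x,y')\text{ and }(x,y)\text{ share a cell of }\cQ_j,\\
d(t_\alpha,z'_\beta)\ge r_{j'}(z_\beta)-\e\ \text{ for all }\alpha,\beta.
\end{gathered}
\end{equation}
By transfer and saturation, $(x,y)$ is right-free over $\bk$ if and only if $(x,y,k_i,k_{i+1})\in\ns\Theta$ for every $i$ and every such $\Theta$. This has two consequences.
\begin{itemize}
\item To prove right-freeness, it suffices to obtain~\eqref{eq:free} with an arbitrarily small additive error in the inequality.
\item Each of the statements ``$\bk$ is a stem'', ``$(x,y)$ is free over $\bk$'' and ``$x\sim_\bk u$'' is a conjunction of standard conditions on the entries involved.
\end{itemize}

Nonpositive curvature improves~\eqref{eq:free} as follows.

\begin{lemma}\label{lem:strong}
Let $(x,y)$ be right-free over $\bk$. Let $t,z$ be finite tuples in $\ns X$, and let $i_0\in\N$ and $\e\in(0,1]$. Then there are $i\ge i_0$ and $y',z'$ such that $(y',z')\sim_{k_i}(y,z)$, $(x,y')\sim_{k_i}(x,y)$, and
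\begin{equation}\label{eq:strong}
d(t_\alpha,z'_\beta)^2\ge d\big(t_\alpha,p_{k_i}(z_\beta)\big)^2+r_{k_i}(z_\beta)^2-\e\quad\text{for all }\alpha,\beta.
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda=\e/2$. Each real sequence $i\mapsto r_{k_i}(z_\beta)^2$ is nonincreasing and bounded. So there is $i\ge i_0$ with $r_{k_{i+1}}(z_\beta)^2\ge r_{k_i}(z_\beta)^2-\lambda^2$ for every $\beta$.

Write $c_\beta=p_{k_i}(z_\beta)$ and $\rho_\beta=r_{k_i}(z_\beta)$. Let $w_{\alpha\beta}$ be the point a fraction $\lambda$ of the way from $c_\beta$ to $t_\alpha$. Apply~\eqref{eq:free} with the points $w_{\alpha\beta}$ as test points. By Lemma~\ref{lem:sim}(c) we have $d(c_\beta,z'_\beta)=\rho_\beta$. Hence, by~\eqref{eq:cat0},
$$
\rho_\beta^2-\lambda^2\le d(w_{\alpha\beta},z'_\beta)^2\le(1-\lambda)\rho_\beta^2+\lambda d(t_\alpha,z'_\beta)^2-\lambda(1-\lambda)d(t_\alpha,c_\beta)^2.
$$
Rearranging, and using $d(t_\alpha,c_\beta)\le 1$, gives~\eqref{eq:strong}.
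\end{proof}

\begin{lemma}\label{lem:distance}
If $(x,y)$ and $(u,v)$ are linked, then $d(u,v)\le\sqrt2\,d(x,y)$.
\end{lemma}

\begin{proof}
Let $\bk$ link the pairs. Apply Lemma~\ref{lem:strong} with $t=(x)$ and $z=(y)$, and put $c=p_{k_i}(y)$. By Lemma~\ref{lem:sim}(b) we have $z'=(y')$ and $d(x,y')=d(x,y)$. Therefore $d(x,c)^2+d(y,c)^2\le d(x,y)^2+\e$. By Lemma~\ref{lem:sim}(c),
$$
d(u,v)\le d(u,c)+d(v,c)=d(x,c)+d(y,c)\le\sqrt{2d(x,y)^2+2\e}.
$$
Now let $\e\to0$.
\end{proof}

\subsection{Transitivity}
The next lemma is the main step. Note that it deduces freeness on the right from the freeness of the same pair on the left.

\begin{lemma}\label{lem:descent}
Let $\bk,\bl$ be stems such that each $k_i$ is at most some $l_j$. Suppose that $(u,v)$ is free over $\bk$, that $(x,y)$ is free over $\bl$, and that $x\sim_\bl u$ and $y\sim_\bl v$. Then $(x,y)$ is free over $\bk$.
\end{lemma}

\begin{proof}
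The hypotheses are symmetric in the two coordinates, so it suffices to prove right-freeness. Fix $i\in\N$, finite tuples $t,z$ in $\ns X$, and $\e\in(0,1]$. Write $k=k_i$ and $k^+=k_{i+1}$, and choose $j_0$ with $l_{j_0}\ge k^+$. We use Lemma~\ref{lem:sim}(a) without comment. By Lemma~\ref{lem:sim}(d) there are tuples $t^1,z^1$ with
\begin{equation}\label{eq:one}
(u,t^1)\sim_k(x,t)\qquad\text{and}\qquad(v,z^1)\sim_{k^+}(y,z).
\end{equation}
In particular, $r_{k^+}(z^1_\beta)=r_{k^+}(z_\beta)$ for every $\beta$.

\smallskip
\emph{Step 1: move $v$.} By Lemma~\ref{lem:net} and transfer, there is a finite set $W\subseteq\ns X$ such that $p_j(t^1_\alpha)$ is within $\e$ of $W$ for every $\alpha$ and every $j\in\ns\N$. Use the right-freeness of $(u,v)$ over $\bk$, with $W$ as the set of test points. It gives $v',z^2$ such that
\begin{equation}\label{eq:two}
(v',z^2)\sim_k(v,z^1),\qquad(u,v')\sim_k(u,v),
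\end{equation}
and
\begin{equation}\label{eq:far}
d\big(p_j(t^1_\alpha),z^2_\beta\big)\ge r_{k^+}(z_\beta)-\e\qquad\text{for all }\alpha,\beta\text{ and all }j\in\ns\N.
\end{equation}

\smallskip
\emph{Step 2: copy the hypotheses to $(u,v')$.} By~\eqref{eq:two} and Lemma~\ref{lem:sim}(d), there are $x',y',\bl'$ such that
$$
(u,v',x',y',\bl')\sim_k(u,v,x,y,\bl).
$$
Standard conditions are preserved by Lemma~\ref{lem:sim}(b). So $\bl'$ is a stem, $l'_{j_0}\ge k$, the pair $(x',y')$ is free over $\bl'$, and $x'\sim_{\bl'}u$ and $y'\sim_{\bl'}v'$. Also $(x',y')\sim_k(x,y)$. By Lemma~\ref{lem:sim}(d) again, choose $t^2,z^3$ with
\begin{equation}\label{eq:three}
(x',t^2)\sim_{\bl'}(u,t^1)\qquad\text{and}\qquad(y',z^3)\sim_{\bl'}(v',z^2).
\end{equation}

\smallskip
\emph{Step 3: move $x'$.} Apply Lemma~\ref{lem:strong} to the pair $(y',x')$ over $\bl'$, with test points $z^3$, companions $t^2$, starting index $j_0$ and error $\e^2$. We obtain $l=l'_j\ge k$ and $x'',t^3$ such that
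\begin{equation}\label{eq:four}
(x'',t^3)\sim_l(x',t^2),\qquad(x'',y')\sim_l(x',y'),\qquad d(t^3_\alpha,z^3_\beta)\ge d\big(p_l(t^2_\alpha),z^3_\beta\big)-\e.
\end{equation}
By~\eqref{eq:three} and Lemma~\ref{lem:sim}(c), we have $p_l(t^2_\alpha)=p_l(t^1_\alpha)$, and this point of $\ns F_l$ is equidistant from $z^3_\beta$ and $z^2_\beta$. Since~\eqref{eq:far} holds at every level, it holds at the level $l$. Therefore
\begin{equation}\label{eq:five}
d(t^3_\alpha,z^3_\beta)\ge r_{k^+}(z_\beta)-2\e\qquad\text{for all }\alpha,\beta.
\end{equation}

\smallskip
\emph{Step 4: return to $(x,t)$.} By~\eqref{eq:four}, \eqref{eq:three} and~\eqref{eq:one} we have $(x'',t^3)\sim_k(x,t)$. Hence there are $y^\sharp,z^\sharp$ with $(x,t,y^\sharp,z^\sharp)\sim_k(x'',t^3,y',z^3)$. Then
\begin{gather*}
(y^\sharp,z^\sharp)\sim_k(y',z^3)\sim_k(v',z^2)\sim_k(v,z^1)\sim_k(y,z),\\
(x,y^\sharp)\sim_k(x'',y')\sim_k(x',y')\sim_k(x,y).
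\end{gather*}
Moreover, $d(t_\alpha,z^\sharp_\beta)=d(t^3_\alpha,z^3_\beta)\ge r_{k^+}(z_\beta)-2\e$ by~\eqref{eq:five}. This is~\eqref{eq:free} with error $2\e$.
\end{proof}

\begin{corollary}\label{cor:transitive}
Being linked is a transitive relation.
\end{corollary}

\begin{proof}
Suppose that $\bl$ links $(x,y)$ to $(u,v)$ and that $\bk$ links $(u,v)$ to $(a,b)$. Since $\ns\N$ is linearly ordered, either each $k_i$ is at most some $l_j$, or each $l_j$ is at most some $k_i$. By symmetry, assume the former. Then $(x,y)$ is free over $\bk$ by Lemma~\ref{lem:descent}. Also $x\sim_\bk u\sim_\bk a$ and $y\sim_\bk v\sim_\bk b$. So $\bk$ links $(x,y)$ to $(a,b)$.
\end{proof}

\subsection{Interchanging two limits}
The \emph{type} of $(x,y)\in(\ns X)^2$ is the ultrafilter
$$
\tp(x,y)=\{A\subseteq X^2:\ (x,y)\in\ns A\}.
$$
Fix sequences $(x_m),(y_n)$ in $X$ and ultrafilters $\U,\V$ on $\N$. Let $U$ consist of those $A\subseteq X^2$ such that, for $\U$-most $m$, one has $(x_m,y_n)\in A$ for $\V$-most $n$. Define $V$ in the same way with the two quantifiers interchanged. The two sides of~\eqref{eq:stable kernel} are the limits of $\kappa$ along $U$ and along $V$.

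\begin{lemma}\label{lem:theta}
Fix $\Theta=\Theta(q,\e,\cP,\cQ)$ and $j\in\N$. For all sufficiently large $j'\in\N$, the set $\Theta_{j,j'}=\{(x,y):(x,y,j,j')\in\Theta\}$ belongs to both $U$ and $V$.
\end{lemma}

\begin{proof}
Fix one of $U,V$. Call a set of index pairs $(m,n)$ \emph{large} if it contains most pairs in the corresponding order of quantifiers. The sets $\Theta_{j,j'}$ increase with $j'$. So assume, for contradiction, that for every $j'$ we have $(x_m,y_n)\notin\Theta_{j,j'}$ on a large set. For each such $(m,n)$, choose tuples $t(j',m,n)$ and $z(j',m,n)$ in $X^q$ for which~\eqref{eq:theta} has no solution.

Put $\eta=\e/2$. The \emph{profile} of $(j',m,n)$ consists of the cell of $\cP_j$ that contains $(y_n,z(j',m,n))$, together with the integers $\lfloor r_{j'}(z_\beta(j',m,n))/\eta\rfloor$ for $\beta\le q$. There are finitely many profiles, and they form a set that does not depend on $j'$. For each $j'$, the profile is therefore constant on a large set $E_{j'}$, and its value is the same for all $j'$ in some infinite set $J\subseteq\N$. Let $Q$ be the cell of $\cQ_j$ that contains $(x_m,y_n)$ on a large set.

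Fix $j_0\in J$ and an integer $L>8q^2/\eta^2$. We will choose $(m,n)\in E_{j_0}$, levels $j_1<\cdots<j_{L+1}$ in $J$, and pairs $(m_a,n_a)\in E_{j_a}$ for $a\le L$, so that
\begin{equation}\label{eq:cell}
(x_m,y_n)\in Q\qquad\text{and}\qquad(x_m,y_{n_a})\in Q\ \text{ for all }a\le L.
\end{equation}
Write $z^a=z(j_a,m_a,n_a)$. After choosing $(m_a,n_a)$, we always take $j_{a+1}$ so large that the hypothesis of Lemma~\ref{lem:few} holds for every entry of $z^a$. This is possible because a finite union of geodesics is compact.

For the ultrafilter $U$, first choose $m$ such that $(m,n)\in E_{j_0}$ and $(x_m,y_n)\in Q$ for $\V$-most $n$, and fix one such $n$. At stage $a$, choose $m_a$ such that $(m_a,n')\in E_{j_a}$ for $\V$-most $n'$. Among these $n'$, choose $n_a$ with $(x_m,y_{n_a})\in Q$.

For the ultrafilter $V$, at stage $a$ choose $n_a$ such that $(m',n_a)\in E_{j_a}$ and $(x_{m'},y_{n_a})\in Q$ for $\U$-most $m'$, and let $m_a$ be one such $m'$. After the last stage, choose $n$ such that $(m',n)\in E_{j_0}$ and $(x_{m'},y_n)\in Q$ for $\U$-most $m'$. Finally, choose $m$ in the intersection of these $L+1$ members of $\U$.

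In either case~\eqref{eq:cell} holds. Put $t=t(j_0,m,n)$ and $z=z(j_0,m,n)$. Apply Lemma~\ref{lem:few} to each of the $q^2$ pairs $(\alpha,\beta)$. By the choice of $L$, there is $a\le L$ such that for all $\alpha,\beta$,
$$
d(t_\alpha,z^a_\beta)\ge r_{j_a}(z^a_\beta)-\eta\ge r_{j_0}(z_\beta)-2\eta.
$$
The second inequality holds because the profiles agree. For the same reason, $(y_{n_a},z^a)$ and $(y_n,z)$ share a cell of $\cP_j$. Together with~\eqref{eq:cell}, this shows that $(y_{n_a},z^a)$ solves~\eqref{eq:theta} for $(x_m,y_n,j,j_0)$ and the tuples $t,z$. This contradicts the choice of $t$ and $z$.
\end{proof}

\begin{lemma}\label{lem:interchange}
There are linked pairs $(x,y)$ and $(u,v)$ with $\tp(x,y)=U$ and $\tp(u,v)=V$.
\end{lemma}

\begin{proof}
The assertion is that a certain family of standard conditions on $(x,y,u,v,\bk)$ has a solution. By saturation, it suffices to satisfy any finitely many of them with standard elements.

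Put $k_1=1$. Given $k_i$, choose $k_{i+1}\ge k_i$ so that, for each of the finitely many sets $\Theta$ involved, both $\Theta_{k_i,k_{i+1}}$ and its transpose belong to $U\cap V$. This is possible by Lemma~\ref{lem:theta}, applied also with the roles of the two sequences exchanged.

Consider each of the finitely many partitions $\cP_{k_i}$ that occur in the conditions $x\sim_\bk u$ and $y\sim_\bk v$. One of its cells contains $x_m$ for $\U$-most $m$, and one contains $y_n$ for $\V$-most $n$. The product of these two cells belongs to $U\cap V$.

It remains to choose $(x,y)$ in the intersection of all these sets and the prescribed members of $U$, and to choose $(u,v)$ likewise for $V$.
\end{proof}

\subsection{Construction of the kernel}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Let $K$ be the compact Hausdorff space of all ultrafilters on the set $X^2$. The metric extends to a continuous function $\bar d:K\to[0,1]$, and $\bar d(\tp(x,y))=d(x,y)$ for $x,y\in\ns X$. Let $\cR\subseteq K\times K$ consist of the diagonal and of all $(\tp(x,y),\tp(u,v))$ with $(x,y)$ and $(u,v)$ linked. This relation is reflexive and symmetric.

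\smallskip
\emph{The relation $\cR$ is closed.} Let $(U,V)$ be a limit of types of linked pairs. Consider the standard conditions which say that $\bk$ links $(x,y)$ to $(u,v)$, together with $(x,y)\in\ns A$ for $A\in U$ and $(u,v)\in\ns B$ for $B\in V$. Any finitely many of them can be satisfied. By saturation they can all be satisfied, so $(U,V)\in\cR$.

\smallskip
\emph{The relation $\cR$ is transitive.} Suppose that $(x,y)$ is linked to $(u,v)$, that $\bk'$ links $(u',v')$ to $(a',b')$, and that $\tp(u,v)=\tp(u',v')$. The last equality means that $(u,v)\sim_1(u',v')$. By Lemma~\ref{lem:sim}(d) there are $a,b,\bk$ with $(u,v,a,b,\bk)\sim_1(u',v',a',b',\bk')$. Then $\bk$ links $(u,v)$ to $(a,b)$, and $\tp(a,b)=\tp(a',b')$. By Corollary~\ref{cor:transitive}, $(x,y)$ is linked to $(a,b)$.

\smallskip
It follows that $K/\cR$ is a compact Hausdorff space and that the quotient map $\pi$ is closed. For a class $\xi\in K/\cR$, put
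$$
f(\xi)=\max_{\pi^{-1}(\xi)}\bar d\qquad\text{and}\qquad g(\xi)=\sqrt2\min_{\pi^{-1}(\xi)}\bar d.
$$
Since $\pi$ is closed, $f$ is upper semicontinuous and $g$ is lower semicontinuous. By Lemma~\ref{lem:distance} we have $f\le g$. The Kat\v etov--Tong theorem~\cite{Kat51,Ton52} states that on a normal space, any such pair admits a continuous function $h$ with $f\le h\le g$.

Define $\kappa_0(x,y)=h(\pi(\tp(x,y)))$ for $x,y\in X$. Then $d\le\kappa_0\le\sqrt2\,d$. By continuity, the limit of $\kappa_0$ along any $U\in K$ equals $h(\pi(U))$. So $\kappa_0$ is stable by Lemma~\ref{lem:interchange}. The kernel $\kappa(x,y)=\frac12(\kappa_0(x,y)+\kappa_0(y,x))$ has all the required properties.
\end{proof}

\section{Reflexive spaces are coarsely stable}\label{sec:reflexive}

\begin{proof}[Proof of Theorem~\ref{thm:reflexive}]
By Zippin's theorem~\cite{Zip88}, every separable reflexive space is isomorphic to a subspace of a reflexive space $E$ with a Schauder basis. After renorming $E$, its basis projections satisfy $\|P_k\|\le1$ and $\|I-P_k\|\le1$. For $x,y\in E$ and $k\in\N$, define
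$$
a_k(x,y)=\min_{l\le k}\|x-P_ly\|,\qquad a_\infty(x,y)=\inf_{k}a_k(x,y),\qquad b_k(x,y)=\|x-P_kx\|+\|P_kx-y\|.
$$
The kernels $a_k$ and $b_k$ are stable, because finite rank images of bounded sequences converge in norm along every ultrafilter.

Fix bounded sequences $(x_m),(y_n)$ and ultrafilters $\U,\V$. Let $y$ be the weak limit of $y_n$ along $\V$. Put $\tau(z)=\lim_{m\to\U}\|x_m-z\|$ and $\alpha=\inf_l\tau(P_ly)$. The iterated limits of $a_k$ equal $\min_{l\le k}\tau(P_ly)$, which decreases to $\alpha$. We claim that both iterated limits of $a_\infty$ equal $\alpha$. They are at most $\alpha$ because $a_\infty\le a_k$.

Suppose first that the inner limit is in $n$. Fix $x\in E$ and $\e>0$, and choose $k$ with $\|x-P_kx\|\le\e$. For $l\ge k$ we have
$$
\|x-P_ly_n\|\ge\|P_kx-P_ky_n\|\ge\|x-P_ky_n\|-\e.
$$
So $a_\infty(x,y_n)\ge a_k(x,y_n)-\e$, and hence $\lim_{n\to\V}a_\infty(x,y_n)\ge a_\infty(x,y)$. The set $\{P_ly\}_{l\in\N}$ is relatively compact, so $\lim_{m\to\U}a_\infty(x_m,y)=\alpha$.

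Suppose next that the inner limit is in $m$. By the same compactness, this limit equals $\inf_l\tau(P_ly_n)$. For any integers $l_n$, the bounded sequence $P_{l_n}y_n$ converges weakly along $\V$. Checking coordinates shows that its limit is $y$ or one of the vectors $P_ly$. The function $\tau$ is convex and continuous, hence weakly lower semicontinuous. Therefore $\lim_{n\to\V}\tau(P_{l_n}y_n)\ge\alpha$, which proves the claim.

Put $e_0=1$ and $e_k=\min\{1,a_k-a_\infty\}$ for $k\in\N$. These kernels are stable and decrease to $0$ pointwise. By the claim, their iterated limits along any fixed sequences and ultrafilters also decrease to $0$. Define
$$
\kappa_0=\sum_{k=1}^\infty(e_{k-1}-e_k)\,b_k.
$$
The partial sums are stable. On a bounded set, the sum over $k>s$ is at most a constant multiple of $e_s$. Hence $\kappa_0$ is stable.

The weights $e_{k-1}-e_k$ are nonnegative and sum to $1$. If the $k$th weight is positive at $(x,y)$, then $a_k(x,y)<a_\infty(x,y)+1\le\|x-y\|+1$. Also $\|x-P_kx\|\le a_k(x,y)$, since $(I-P_k)(x-P_ly)=x-P_kx$ for $l\le k$. For such $k$, it follows that
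$$
\|x-y\|\le b_k(x,y)\le2\|x-P_kx\|+\|x-y\|\le3\|x-y\|+2.
$$
The same bounds therefore hold for $\kappa_0$ and for its symmetrization. Apply Lemma~\ref{lem:metric} with $C=3$.
\end{proof}

\section{Remarks on the constant}\label{sec:constant}

The metric of a Hadamard space need not itself be stable, and the factor $\sqrt2$ in Theorem~\ref{thm:kernel} cannot be reduced. Consider the bipartite metric graph with vertices $\{\xi_m\}_{m\in\N}$ and $\{\eta_n\}_{n\in\N}$, in which $\xi_m$ and $\eta_n$ are joined by an edge of length $\pi/2$ exactly when $m\le n$. Every cycle has length at least $2\pi$. So the Euclidean cone $X$ over this graph is a separable Hadamard space~\cite[Chapter~II.3]{BH99}.

Let $x_m$ and $y_n$ be the points at distance $1$ from the apex in the directions $\xi_m$ and $\eta_n$. Then $d(x_m,y_n)=\sqrt2$ if $m\le n$, and $d(x_m,y_n)=2$ if $m>n$. Suppose that $\kappa$ is a stable kernel on $X$ with $d\le\kappa\le Cd$. For nonprincipal ultrafilters $\U$ and $\V$ we have
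$$
2\le\lim_{n\to\V}\lim_{m\to\U}\kappa(x_m,y_n)=\lim_{m\to\U}\lim_{n\to\V}\kappa(x_m,y_n)\le C\sqrt2.
$$
Hence $C\ge\sqrt2$.

\end{document}
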